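# Finite-Time Blow-up for Defocusing Schrödinger Systems with Polynomial Potentials in the Whole Supercritical Range

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies global regularity for the system $i\partial_tu+\Delta u=\nabla F(u)$ on $\mathbb R^d$, where $F$ is a positive definite, phase-invariant form of degree $p+1$ on $\mathbb C^m$. We show that regularity fails for every energy-supercritical pair $(d,p)$ with $p$ odd: for suitable $m$ and $F$, a solution with Schwartz data blows up in finite time. This covers cubic systems in every dimension $d\ge5$, quintic systems for $d\ge4$, and septic systems for $d\ge3$. There is no forcing term, and the singularity is an isolated point of spacetime, reached at the self-similar rate. The proof realizes explicit conserved densities by an algebraic map. It then obtains $F$, with exactly the required degree, as a smooth exact penalty function for the image of this map.

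## 1 Introduction

We are concerned with the nonlinear Schrödinger system

$$
i\partial_tu+\Delta u=\nabla F(u),\qquad u(t,x)\in\mathbb C^m,\quad x\in\mathbb R^d, \tag{NLS}
$$

where the gradient refers to the real inner product of $\mathbb C^m$. We call $F$ a *defocusing form of degree $p+1$* if it is a real polynomial in $\operatorname{Re}u$ and $\operatorname{Im}u$ such that

$$
F(\lambda u)=|\lambda|^{p+1}F(u)\quad(\lambda\in\mathbb C),\qquad F(u)>0\quad(u\ne0).
$$

The following condition on the parameters is in force in all statements.

**Assumption 1.1 (Energy-supercritical range).** We have $d\ge3$, and $p$ is an odd integer with $p>1+\frac4{d-2}$.

The scalar defocusing equation is the case $m=1$, $F(u)=|u|^{p+1}/(p+1)$. Quartic forms give the coupled cubic systems of nonlinear optics and of multicomponent condensates. Every such system conserves mass, momentum and the positive energy $\int\frac12|\nabla u|^2+F(u)$. Schwartz data generate a unique Schwartz solution, which continues as long as its $L^\infty$ norm stays bounded. We refer to [4, 14] for this local theory.

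### 1.1 Motivation

Assumption 1.1 excludes few pairs with odd $p\ge3$. If $d\le2$ or $(d,p)=(3,3)$, the energy gives global regularity for every defocusing form. The other two pairs, $(3,5)$ and $(4,3)$, are energy-critical, and the scalar equation is globally regular there [5, 12]. Bourgain [1] conjectured that global regularity persists for supercritical defocusing equations.

Two lines of work have produced singularities. The first treats the scalar equation at particular parameters. Merle, Raphaël, Rodnianski and Szeftel [9] obtained blow-up for $(d,p)\in\{(5,9),(6,5),(8,3),(9,3)\}$ from imploding compressible flows, and non-radial solutions followed in [3]. The mechanism in [9] requires $4/(p-1)<d-2\sqrt d$, which excludes cubic nonlinearities for $d\le7$. Recently, Buck, Carballeira, Gómez-Serrano and Shi [2] obtained blow-up in dimensions three and four, and for the pair $(5,7)$. Stable blow-up on $\mathbb T^{12}$ with a large odd power is proved in [11].

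The second line reaches the whole supercritical range by enlarging the class of equations. Tao [16], after treating wave systems in [15], constructed blow-up for a system with a positive smooth potential and a smooth forcing term. He conjectured that the forcing can be removed. His potential is obtained by smooth extension from the range of the solution, so it is selected from an infinite-dimensional space. The construction does not yield a polynomial.

This leaves the question of whether a polynomial nonlinearity restores global regularity for some supercritical pair. To our knowledge, no blow-up was known for any defocusing cubic system (NLS) in dimensions $5$, $6$ or $7$. Approximating a smooth potential does not answer the question, because scaling fixes the degree of $F$ and the equation must hold exactly.

### 1.2 Contributions

This paper makes two contributions.

**Blow-up for every supercritical pair.** The answer to the question above is negative in all cases.

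**Theorem 1.2.** *Under Assumption 1.1, there exist $m\ge1$, a defocusing form $F$ of degree $p+1$ on $\mathbb C^m$, a time $T>0$, and a smooth solution $u$ of (NLS) on $([-T,T]\times\mathbb R^d)\setminus\{(0,0)\}$ with the following properties. The map $t\mapsto u(t)$ is smooth with values in the Schwartz space for $t\neq0$, and*

$$
C^{-1}|t|^{-\frac1{p-1}}\le\|u(t)\|_{L^\infty}\le C|t|^{-\frac1{p-1}},\qquad 0<|t|\le T.
$$

*In particular, the solution with Schwartz data $u(-T)$ blows up in finite time.*

For odd $p$, this proves Tao's conjecture with the stronger conclusion that the potential is a polynomial. The number $m$ is large, and the theorem makes no claim about the scalar equation.

**Potentials of prescribed degree.** We give a method for prescribing the gradient of a positive form of fixed degree along a compact manifold. We tensor the field with a high tensor power of a nearly constant unit vector. Raising the power leaves all conserved densities unchanged, while more and more functions on the manifold become linear functions of the field. A multiplier term and a quadratic penalty then produce $F$.

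### 1.3 Notations

We write $\langle u,v\rangle=\operatorname{Re}(v^*u)$. Repeated spatial indices are summed. For a vector-valued map $\Phi$, the symbol $|\mathrm d\Phi|^2$ denotes the symmetric tensor $\langle\partial_\mu\Phi,\partial_{\mu'}\Phi\rangle$. For a one-form $\alpha$, we put $\alpha^2=\alpha\otimes\alpha$. Throughout,

$$
a=\frac2{p-1},\qquad b=2a+2=a(p+1).
$$

Thus $0<a\le1$ and $ap=a+2$, and supercriticality means $b<d$. On $Z=\mathbb R^{1+d}\setminus\{0\}$ we use

$$
\rho=(t^2+|x|^4)^{1/4},\quad \tau=\log\rho,\quad s=\frac t{\rho^2},\quad y=\frac x\rho,\quad q=|y|^2,
$$

so that $s^2+q^2=1$. For $h>0$, we put $L_h=ih\partial_t+h^2\Delta$.

### 1.4 Organization

Section 2 sets up the algebraic framework and proves the auxiliary lemmas. Section 3 constructs $F$ together with a discretely self-similar solution. Section 4 localizes this solution and proves Theorem 1.2. Section 5 concludes.

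## 2 Preliminaries

We first define the function algebras in which the construction takes place. We then record the conservation laws and prove three algebraic lemmas.

### 2.1 Definitions

As in [16], we pass to a compact quotient of spacetime. Let $X$ be the quotient of $Z$ by the dilation $(t,x)\mapsto(e^{4\pi}t,e^{2\pi}x)$. The functions $(\cos\tau,\sin\tau,s,y)$ identify $X$ with the algebraic manifold $S^1\times\{s^2+|y|^4=1\}$. We regard tensors on $X$ as invariant tensors on $Z$.

The vector fields $D_t=\rho^2\partial_t$ and $D_j=\rho\partial_j$ form a global frame on $X$. The dual coframe $\omega^t,\omega^j$ satisfies

$$
\mathrm d\tau=\tfrac12s\,\omega^t+qy_j\omega^j,\qquad \mathrm ds=\omega^t-2s\,\mathrm d\tau,\qquad \mathrm dy_j=\omega^j-y_j\,\mathrm d\tau. \tag{2.1}
$$

Hence the algebra $\mathcal A=\mathbb R[\cos\tau,\sin\tau,s,y]\subset C^\infty(X)$ is stable under the frame. It is dense in $C^1(X)$ by the Weierstrass theorem.

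**Definition 2.1.** A function on $X$ is *regular* if it equals $f_1/f_2$ with $f_1,f_2\in\mathcal A$ and $f_2>0$. A tensor is regular if its frame components are. A *phase* is a function $\theta=2\arctan f$ with $f\in\mathcal A$.

For a phase $\theta$, the functions $\cos\theta$ and $\sin\theta$ and the form $\mathrm d\theta$ are regular. Every covector at every point of $X$ is the differential of a phase.

**Definition 2.2.** An algebra $\mathcal B\subset C^\infty(X)$ is *admissible* if $\mathcal B=\mathcal A[f_1^{-1/2},\dots,f_l^{-1/2}]$ for finitely many positive $f_i\in\mathcal A$. We write $\mathcal B_{\mathbb C}=\mathcal B+i\mathcal B$. A *character* is a unital $\mathbb R$-algebra homomorphism $\mathcal B\to\mathbb R$. A *unit generator* is a vector $c=(c_1,\dots,c_r)$ whose entries generate $\mathcal B$ and which satisfies $|c|^2=1$.

Admissible algebras are stable under the frame. Any finite collection of regular functions and square roots of positive regular functions lies in an admissible algebra.

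For a unit generator $c$, a number $\kappa\in(0,1)$ and an integer $n\ge1$, we define

$$
\psi_n=\big(\sqrt{1-\kappa/n},\ \sqrt{\kappa/n}\;c\big),\qquad \Psi_n=\psi_n^{\otimes n}.
$$

Since $\psi_n$ is a real unit vector, the product rule gives

$$
|\Psi_n|=1,\qquad |\mathrm d\Psi_n|^2=n|\mathrm d\psi_n|^2=\kappa|\mathrm dc|^2. \tag{2.2}
$$

These quantities do not depend on $n$. On the other hand, the entries of $\Psi_n$ span all polynomials in $c$ of degree at most $n$.

### 2.2 Conservation laws

The *densities* of a smooth map $v:Z\to\mathbb C^m$ are

$$
M=|v|^2,\qquad \eta=h\langle iv,\mathrm dv\rangle,\qquad g=h^2|\mathrm dv|^2.
$$

With a function $W$ in the role of $F(v)$, the laws of mass, momentum and energy and Euler's identity read

$$
\partial_tM+2\partial_k\eta_k=0, \tag{2.3}
$$

$$
\partial_t\eta_j+\partial_k\Pi_{jk}=0,\qquad \Pi_{jk}=2g_{jk}+\big((p-1)W-\tfrac12h^2\Delta M\big)\delta_{jk}, \tag{2.4}
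$$

$$
\partial_t\big(\tfrac12g_{kk}+W\big)=\partial_kg_{kt}, \tag{2.5}
$$

$$
\eta_t=\tfrac12h^2\Delta M-g_{kk}-(p+1)W. \tag{2.6}
$$

Here the components refer to the coordinates $(t,x)$. The next computation appears in [16] for $h=1$.

**Lemma 2.3.** *Suppose that $W$ and the densities of $v$ satisfy (2.3)–(2.6). Then*

$$
\langle L_hv,v\rangle=(p+1)W,\qquad \langle L_hv,iv\rangle=0,\qquad \langle L_hv,\mathrm dv\rangle=\mathrm dW.
$$

*Proof.* For $\mu\in\{t,1,\dots,d\}$, the product rule gives

$$
\begin{aligned}
\langle L_hv,v\rangle&=-\eta_t+\tfrac12h^2\Delta M-g_{kk},\\
\langle L_hv,iv\rangle&=h\big(\tfrac12\partial_tM+\partial_k\eta_k\big),\\
\langle L_hv,\partial_\mu v\rangle&=\tfrac12(\partial_t\eta_\mu-\partial_\mu\eta_t)+\partial_kg_{k\mu}-\tfrac12\partial_\mu g_{kk}.
\end{aligned}
$$

The first two claims follow from (2.6) and (2.3). The third follows from (2.5) for $\mu=t$, and from (2.4) and (2.6) for $\mu=j$. ∎

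### 2.3 Algebraic lemmas

We use Schmüdgen's theorem [13] in the following form: *if an ideal of $\mathbb R[x_1,\dots,x_r]$ has a compact real zero set, then every polynomial that is strictly positive on this set is a sum of squares modulo the ideal.*

**Lemma 2.4.** *Let $\mathcal B$ be admissible.*

1. *Every character agrees, on the regular functions in $\mathcal B$, with evaluation at a point of $X$. Every element of $\mathcal B$ is bounded on the set of characters.*
2. *An element that is positive at all characters is a sum of squares in $\mathcal B$. Moreover, $\mathcal B$ has a unit generator.*
3. *Suppose that $\varphi_\nu,e_\nu\in\mathcal B$ and $\sum_\nu\varphi_\nu\,\mathrm de_\nu=0$ on $X$. Then $\sum_\nu\varphi_\nu\otimes e_\nu\in\mathcal B\otimes_{\mathbb R}\mathcal B$ is a finite sum of tensors*

$$
\lambda\otimes ff'-\lambda f\otimes f'-\lambda f'\otimes f,\qquad \lambda,f,f'\in\mathcal B. \tag{2.7}
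$$

*Proof.* A character $\sigma$ preserves the two equations defining $X$. On $\mathcal A$ it is therefore evaluation at some $z\in X$. If $f=f_1/f_2\in\mathcal B$ is regular, then $\sigma(f)f_2(z)=f_1(z)$, so $\sigma(f)=f(z)$. For the adjoined generators we have $\sigma(f_i^{-1/2})=\pm f_i(z)^{-1/2}$. This proves part 1.

The characters form the real zero set of the ideal of relations among finitely many generators $e_i$. This set is compact by part 1, so Schmüdgen's theorem gives the first claim of part 2. In particular, $C-\sum e_i^2=\sum(e'_l)^2$ for a large constant $C$ and some $e'_l\in\mathcal B$. Then $C^{-1/2}(e,e')$ is a unit generator.

The quotient of $\mathcal B\otimes\mathcal B$ by the span of (2.7) is the module $\Omega$ of Kähler differentials, in which $\varphi\otimes e$ represents $\varphi\,\mathrm de$. Inside $\Omega$, define $\mathrm d\tau=\cos\tau\,\mathrm d(\sin\tau)-\sin\tau\,\mathrm d(\cos\tau)$, and define $\omega^t,\omega^j$ by the last two formulas in (2.1). Differentiating the equations of $X$ gives the first formula in (2.1), together with

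$$
\mathrm d(\cos\tau)=-\sin\tau\,\mathrm d\tau,\qquad \mathrm d(\sin\tau)=\cos\tau\,\mathrm d\tau.
$$

We also have $\mathrm d(f_i^{-1/2})=-\frac12f_i^{-3/2}\mathrm df_i$ in $\Omega$. Hence $\omega^t,\omega^1,\dots,\omega^d$ generate $\Omega$. They are pointwise independent on $X$, so an element of $\Omega$ that vanishes on $X$ is zero. This proves part 3. ∎

The next lemma decomposes a prescribed mean and covariance into finitely many phases.

**Lemma 2.5.** *Let $\alpha$ be a regular one-form and $\gamma$ a regular positive definite tensor. There are phases $\theta_1,\dots,\theta_K$ and positive regular functions $w_1,\dots,w_K$ such that*

$$
\sum_kw_k\,(1,\mathrm d\theta_k,\mathrm d\theta_k^2)=(1,\alpha,\alpha^2+\gamma). \tag{2.8}
$$

*The matrix $\mathsf T$ of the linear map of $w$ on the left has a right inverse $\mathsf T^+$ with regular entries. If $\alpha$ is a polynomial in $h$ with regular coefficients, the same phases serve for all small $h$, and the weights converge in $C^1$ to positive limits as $h\to0$.*

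*Proof.* Denote the right side of (2.8) by $\zeta$, and fix $z\in X$. We claim that $\zeta(z)$ is interior to the convex cone generated by the triples $(1,\xi,\xi^2)$ with $\xi\in T_z^*X$. Otherwise, separation gives a nonzero nonnegative polynomial in $\xi$ of degree at most two whose mean is nonpositive under the Gaussian law with mean $\alpha(z)$ and covariance $\gamma(z)$. This is impossible.

Thus $\zeta(z)$ is interior to a cone generated by finitely many triples, and we realize these by phases. The property persists near $z$. By compactness, one finite family of phases works at every point. Then $\mathsf T$ is everywhere surjective, $\mathsf T^+=\mathsf T^\top(\mathsf T\mathsf T^\top)^{-1}$ is regular, and (2.8) has a strictly positive solution at each point.

For any $w'$, the vector

$$
w=w'+\mathsf T^+(\zeta-\mathsf Tw') \tag{2.9}
$$

solves (2.8). Constant choices of $w'$ give smooth positive solutions locally, and a partition of unity gives one globally. Approximate this global solution uniformly by $w'\in\mathcal A^K$. Then (2.9) is regular and positive. For the last claim, make these choices at $h=0$ and vary only $\zeta$ in (2.9). ∎

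We finish with an exact algebraic version of Nash's theorem [10] for maps into spheres. The proof uses Nash's twist, and cancels its error term inside $\Psi_n$. An approximate algebraic version, also based on the twist, is given in [7].

**Lemma 2.6.** *Let $\gamma$ be a regular positive definite tensor and $\mathcal B_0$ an admissible algebra. There exist an admissible $\mathcal B\supset\mathcal B_0$, a unit generator $c$ of $\mathcal B$, a number $\kappa\in(0,1)$ and a vector $\Phi$ with entries in $\mathcal B$ such that*

$$
|\Phi|=1,\qquad |\mathrm d\Phi|^2=\gamma-\kappa|\mathrm dc|^2.
$$

*Proof.* Lemma 2.5 with $\alpha=0$ gives $\gamma=\sum w_k\,\mathrm d\theta_k^2$. Choose an admissible $\mathcal B\supset\mathcal B_0$ containing all $w_k$, $\cos\theta_k$, $\sin\theta_k$ and the entries of $\mathsf T^+$. Let $c$ be a unit generator. Then $|\mathrm dc|^2=\sum w_k'\,\mathrm d\theta_k^2$, where $w'=\mathsf T^+(0,0,|\mathrm dc|^2)\in\mathcal B^K$.

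By Lemma 2.4, for small $\kappa$ each $w_k-2\kappa w_k'$ is positive at all characters, and is therefore a sum of squares. Repeating phases as needed, we obtain

$$
\gamma=2\kappa|\mathrm dc|^2+\sum_lf_l^2\,\mathrm d\theta_l^2,\qquad f_l\in\mathcal B.
$$

For some $n_0$, the vector $f=(f_l)$ equals $J\Psi_{n_0}$ with a constant real matrix $J$. Take an integer $\Lambda>\|J\|$ and set

$$
\Phi=\Big((\mathrm{Id}-\Lambda^{-2}J^\top J)^{1/2}\Psi_{n_0},\ \big(\Lambda^{-1}f_l\cos\Lambda\theta_l\big)_l,\ \big(\Lambda^{-1}f_l\sin\Lambda\theta_l\big)_l\Big).
$$

Its entries lie in $\mathcal B$. By (2.2), the first block has squared length $1-\Lambda^{-2}|f|^2$ and induces the tensor $\kappa|\mathrm dc|^2-\Lambda^{-2}|\mathrm df|^2$. The other two blocks together have squared length $\Lambda^{-2}|f|^2$ and induce $\Lambda^{-2}|\mathrm df|^2+\sum f_l^2\,\mathrm d\theta_l^2$. Adding these contributions proves the lemma. ∎

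## 3 Construction of a self-similar solution

We choose the densities first, then the field, and finally the potential. This order is due to Tao [15, 16]. Here each step must be algebraic and exact. Figure 1 summarizes the argument.

$$
\boxed{\begin{array}{c}\text{densities}\\ \text{Prop. 3.1}\end{array}}
\xrightarrow{\text{Lemmas 2.5, 2.6}}
\boxed{\begin{array}{c}\text{field}\\ \text{Prop. 3.2}\end{array}}
\xrightarrow{\text{Lemmas 3.3–3.5}}
\boxed{\begin{array}{c}\text{defocusing form}\\ \text{Theorem 3.6}\end{array}}
$$

*Figure 1: Steps in the construction of the self-similar solution.*

### 3.1 The densities

Polynomial identities extend from $\{t\le0\}$ to all of $X$. We therefore need positive densities for both signs of $t$, whereas a half-space suffices in [16]. From [16] we keep the divergence ansatz for the mass and the observation that $g_{kt}$, $g_{tt}$ and $\eta_t$ can be chosen last.

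**Proposition 3.1.** *There are $M$, $\eta^h$, $g^h$, $W^h$ on $Z$ with the following properties.*

1. *They satisfy (2.3)–(2.6) for every $h\ge0$.*
2. *The tensors $\rho^{2a}M$, $\rho^{2a}\eta^h$, $\rho^{2a}g^h$ and $\rho^bW^h$ are regular on $X$ and affine in $h^2$. The function $M$ does not depend on $h$.*
3. *We have $M>0$ and $W^0>0$, and $g^0-(\eta^0)^2/M$ is positive definite.*

*Proof.* **Mass.** Let $B=\rho^{-2a}$. From $\partial_j\rho=qy_j$ and $\partial_t\rho=s/(2\rho)$ we obtain

$$
\partial_tB=-as\rho^{-b},\qquad \partial_t^2B=a\big(a+1-(a+2)q^2\big)\rho^{-b-2}.
$$

Put

$$
M=\partial_k(x_kB)=(d-2aq^2)\rho^{-2a},\qquad \eta_j=-\tfrac12x_j\partial_tB=\tfrac a2sy_j\rho^{-2a-1}.
$$

Then (2.3) holds. Since $b<d$, we have $d-2aq^2>2$, and so $M>0$.

**Momentum.** Put $\Pi_{jk}=P_1\delta_{jk}+P_2(|x|^2\delta_{jk}-x_jx_k)$, where

$$
P_1=\frac a2\rho^{-b},\qquad P_2=-\frac a{2(d-1)}\big(bq+a+1-(a+2)q^2\big)\rho^{-b-2}.
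$$

Because $P_2$ is radial,

$$
\partial_k\Pi_{jk}=\partial_jP_1-(d-1)P_2x_j=\tfrac12x_j\partial_t^2B=-\partial_t\eta_j.
$$

We claim that the matrix $\Pi_{jk}-2\eta_j\eta_k/M$ is positive definite. Its radial eigenvalue is

$$
\frac a2\rho^{-b}\Big(1-\frac{as^2q}{d-2aq^2}\Big)>0.
$$

Its other eigenvalues equal $\frac a{2(d-1)}\rho^{-b}\varpi(q)$, where $0\le q\le1$ and

$$
\varpi(q)=d-1-(a+1)q-(2a+2)q^2+(a+2)q^3.
$$

If $a\ge\frac12$, we write

$$
\varpi(q)=(d-b)+(1-q)\big(2a+1+aq-(a+2)q^2\big).
$$

The last factor is concave, with endpoint values $2a+1$ and $2a-1\ge0$. Hence $\varpi\ge d-b>0$. If $a<\frac12$, we use $d\ge3$ and $\partial_a\varpi=-q(1+2q-q^2)<0$ for $0<q\le1$. Comparison with $d=3$, $a=\frac12$ gives

$$
\varpi(q)>(1-q)^2\big(2+\tfrac52q\big)\ge0\qquad(0<q\le1).
$$

Also $\varpi(0)=d-1>0$. The claim follows.

**Energy.** Let $\varepsilon>0$. We claim that there is $A$ with $\rho^bA\in\mathcal A$ and

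$$
\varepsilon\rho^{-b}<\Pi_{kk}-4\partial_k(x_kA)<3\varepsilon\rho^{-b}. \tag{3.1}
$$

Let $f=\frac14(\Pi_{kk}-2\varepsilon\rho^{-b})$. For $0<\varepsilon_1<1$, the function $A_1(t,x)=\int_{\varepsilon_1}^1f(t,\lambda x)\lambda^{d-1}\,\mathrm d\lambda$ is smooth on $Z$, and $\rho^bA_1$ is dilation invariant. Moreover,

$$
\partial_k(x_kA_1)=f(t,x)-\varepsilon_1^df(t,\varepsilon_1x).
$$

Since $\rho(t,\varepsilon_1x)\ge\varepsilon_1\rho(t,x)$, the last term is $O(\varepsilon_1^{d-b}\rho^{-b})$. As $b<d$, the function $A_1$ satisfies (3.1) for small $\varepsilon_1$. Approximating $\rho^bA_1$ in $C^1(X)$ by an element of $\mathcal A$ gives $A$.

Note that $d(p-1)>4$. Define

$$
\begin{gathered}
W^h=\frac{\Pi_{kk}-4\partial_k(x_kA)+\frac d2h^2\Delta M}{d(p-1)-4},\\
g^h_{jk}=\tfrac12\Pi_{jk}-\tfrac12\big((p-1)W^h-\tfrac12h^2\Delta M\big)\delta_{jk},\\
g_{kt}=x_k\partial_tA,\qquad g_{tt}=C_*\rho^{-b-2},
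\end{gathered}
$$

and define $\eta_t^h$ by (2.6). Then (2.4) holds. Taking the trace gives $\frac12g^h_{kk}+W^h=\partial_k(x_kA)$, which implies (2.5). Property 2 follows from these formulas and (2.1).

By (3.1), $\rho^bW^0$ is positive and of size $O(\varepsilon)$. For small $\varepsilon$, the spatial block of $g^0-(\eta^0)^2/M$ is therefore positive definite. The constant $C_*$ enters only the $tt$ entry. By compactness of $X$, the whole tensor is positive definite for large $C_*$. ∎

### 3.2 The field

We now realize these densities by a family of algebraic maps indexed by $n$.

**Proposition 3.2.** *There exist $h>0$, an admissible algebra $\mathcal B$ with a unit generator $c$, a number $\kappa\in(0,1)$, a positive regular function $\widetilde W\in\mathcal B$, and a vector $V\in\mathcal B_{\mathbb C}^{m_0}$ with $|V|^{-2}\in\mathcal B$, such that the following holds. For every $n\ge1$, the maps*

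$$
U=V\otimes\Psi_n,\qquad \Gamma=\rho^{a+2}L_h(\rho^{-a}U)
$$

*on $X$ satisfy*

$$
\langle\Gamma,U\rangle=(p+1)\widetilde W,\qquad \langle\Gamma,iU\rangle=0,\qquad \langle\Gamma,\mathrm dU\rangle=\mathrm d\widetilde W. \tag{3.2}
$$

*Proof.* With the data of Proposition 3.1, define the regular tensors

$$
\alpha^h=\frac{\eta^h}M,\qquad \gamma^h=\frac{g^h}M-(\alpha^h)^2-h^2\Big(\frac{\mathrm dM}{2M}\Big)^2.
$$

The tensor $\gamma^0$ is positive definite. Apply Lemma 2.5 to $\alpha^h$ and $\frac12\gamma^0$, and put $\Phi_1=(\sqrt{w_k}\,e^{i\theta_k/h})_k$. By (2.8),

$$
|\Phi_1|=1,\qquad h\langle i\Phi_1,\mathrm d\Phi_1\rangle=\alpha^h,\qquad h^2|\mathrm d\Phi_1|^2=(\alpha^h)^2+\tfrac12\gamma^0+h^2\sum_k\frac{\mathrm dw_k^2}{4w_k}.
$$

Here $\mathrm dw_k^2$ means $(\mathrm dw_k)^2$, and the last sum stays bounded as $h\to0$. Fix $h$, with $1/h$ an integer, so small that $W^h>0$ and the regular tensor

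$$
\gamma'=h^{-2}\big(\gamma^h-\tfrac12\gamma^0\big)-\sum_k\frac{\mathrm dw_k^2}{4w_k}
$$

is positive definite. Put $\widetilde W=\rho^bW^h$ and $R=(d-2aq^2)^{1/2}$.

Choose an admissible $\mathcal B_0$ containing $\widetilde W$, $R^{\pm1}$ and all $\sqrt{w_k}$, $\cos\theta_k$, $\sin\theta_k$. Lemma 2.6 supplies $\mathcal B$, $c$, $\kappa$ and a real unit vector $\Phi_2$ with $|\mathrm d\Phi_2|^2=\gamma'-\kappa|\mathrm dc|^2$. Set $V=R\,\Phi_1\otimes\Phi_2$.

Let $\Phi=\Phi_1\otimes\Phi_2\otimes\Psi_n$. The last two factors are real unit vectors, so the cross terms vanish. Using (2.2), we get

$$
h\langle i\Phi,\mathrm d\Phi\rangle=\alpha^h,\qquad h^2|\mathrm d\Phi|^2=h^2|\mathrm d\Phi_1|^2+h^2\gamma'=(\alpha^h)^2+\gamma^h.
$$

Hence $v=\rho^{-a}U=\sqrt M\,\Phi$ has densities $(M,\eta^h,g^h)$, and Lemma 2.3 applies. Its first two identities give the first two in (3.2). Its third becomes

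$$
\langle\Gamma,\mathrm dU\rangle-a\langle\Gamma,U\rangle\,\mathrm d\tau=\mathrm d\widetilde W-b\widetilde W\,\mathrm d\tau.
$$

The $\mathrm d\tau$ terms cancel because $b=a(p+1)$. ∎

### 3.3 The potential

We fix the objects of Proposition 3.2, so that only $n$ varies. The map $U$ takes values in $\mathbb C^m=\mathbb C^{m_0}\otimes(\mathbb C^{r+1})^{\otimes n}$. Our goal is a defocusing form with $\nabla F(U)=\Gamma$.

We use the structure of smooth exact penalty functions, as in Fletcher [6] and Xiao and Liu [17]. One first corrects the normal derivative of a function along a constraint manifold without changing its values there. One then adds a quadratic penalty, which does not affect the gradient on the manifold. The additional difficulty here is to keep the degree equal to $p+1$, which can be as low as four.

Let $\mathcal E_n\subset\mathcal B_{\mathbb C}$ be the complex span of the entries of $U$. It is spanned by the functions $V_ic^I$ with multi-indices $|I|\le n$. Every $f\in\mathcal B_{\mathbb C}$ equals $\sum_iV_i\,(f\overline{V_i}|V|^{-2})$. Consequently,

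$$
\mathcal E_1\subset\mathcal E_2\subset\cdots,\qquad \bigcup_n\mathcal E_n=\mathcal B_{\mathbb C}. \tag{3.3}
$$

We first express $\Gamma$ through Hermitian forms, with coefficients in a space that does not grow with $n$.

**Lemma 3.3.** *There is a finite-dimensional subspace $E\subset\mathcal B$ containing $1$ and $\widetilde W$ with the following property. For every $n\ge2$, there are Hermitian forms $Q_\nu$ on $\mathbb C^m$ and functions $\varphi_\nu,e_\nu\in E$ such that*

$$
Q_\nu(U)=e_\nu,\qquad \sum_\nu\varphi_\nu\nabla Q_\nu(U)=\Gamma,\qquad \sum_\nu\varphi_\nu\,\mathrm de_\nu=\mathrm d\widetilde W.
$$

*Proof.* Write $\psi=\psi_n$. Let $S$ be the orthogonal projection that averages over permutations of the last $n$ tensor factors. It fixes $U$ and $\Gamma$.

The operator $\rho^{a+2}L_h\rho^{-a}$ has order two in the frame, with coefficients in $\mathcal A+i\mathcal A$. Each term in the Leibniz expansion of $\Gamma$ therefore differentiates at most two factors $\psi$. After applying $S$, we may move those factors to the first two positions. Thus

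$$
\Gamma=S\big(\Gamma'\otimes\psi^{\otimes(n-2)}\big),\qquad U=U'\otimes\psi^{\otimes(n-2)},\qquad U'=V\otimes\psi\otimes\psi.
$$

Both $\Gamma'$ and $U'$ take values in $\mathbb C^{m'}$, where $m'=m_0(r+1)^2$. The entries of $\psi$ are constant multiples of $1,c_1,\dots,c_r$. Hence the entries of $\Gamma'$ and $U'$ lie in a finite-dimensional subspace of $\mathcal B_{\mathbb C}$ independent of $n$.

The function $U'^*\Gamma'=U^*\Gamma$ is real by (3.2), and $|U'|=|V|$. It follows that the matrix

$$
\mathsf N=|V|^{-2}\big(\Gamma'U'^*+U'\Gamma'^*\big)-|V|^{-4}(U'^*\Gamma')\,U'U'^*
$$

is Hermitian and satisfies $\mathsf NU'=\Gamma'$. Expand $\mathsf N=\sum\varphi_\nu\mathsf E_\nu$ in a fixed real basis of the Hermitian $m'\times m'$ matrices, and put

$$
Q_\nu(u)=\tfrac12\langle(\mathsf E_\nu\otimes\mathrm{Id})Su,Su\rangle,\qquad e_\nu=\tfrac12\langle\mathsf E_\nu U',U'\rangle.
$$

The functions $\varphi_\nu$ and $e_\nu$ lie in a finite-dimensional subspace of $\mathcal B$ independent of $n$. We have $Q_\nu(U)=e_\nu$ and $\nabla Q_\nu(U)=S(\mathsf E_\nu U'\otimes\psi^{\otimes(n-2)})$, which gives the first two identities. The chain rule and (3.2) give $\sum\varphi_\nu\,\mathrm de_\nu=\langle\Gamma,\mathrm dU\rangle=\mathrm d\widetilde W$. ∎

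Next we obtain the correct gradient, without regard to sign.

**Lemma 3.4.** *For all large $n$, there is a real polynomial $F_0$ on $\mathbb C^m$ such that $F_0(\lambda u)=|\lambda|^{p+1}F_0(u)$ for $\lambda\in\mathbb C$, and*

$$
F_0(U)=\widetilde W,\qquad \nabla F_0(U)=\Gamma.
$$

*Proof.* Consider the kernel of the map $\varphi\otimes e\mapsto\varphi\,\mathrm de$ on $E\otimes E$. It is finite-dimensional and independent of $n$. Apply Lemma 2.4(3) to a basis of this kernel. We obtain a finite-dimensional space $E'\supset E$ such that, for every $n\geq 2$,

$$
\sum_\nu\varphi_\nu\otimes e_\nu-1\otimes\widetilde W=\sum_l\big(\lambda_l\otimes f_lf_l'-\lambda_lf_l\otimes f_l'-\lambda_lf_l'\otimes f_l\big) \tag{3.4}
$$

with $\lambda_l,f_l,f_l',f_lf_l'\in E'$.

By (3.3), $E'\subset\mathcal E_n$ for large $n$. We can then choose complex-linear functionals $\ell_e$ on $\mathbb C^m$, depending linearly on $e\in E'$, such that $\ell_e(U)=e$. Write $[e]=\operatorname{Re}\ell_e$, and define

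$$
Y_l=[f_lf_l']-\operatorname{Re}\big(\ell_{f_l}\overline{\ell_{f_l'}}\big).
$$

Since $f_l$ and $f_l'$ are real,

$$
Y_l(U)=0,\qquad \nabla Y_l(U)=\nabla[f_lf_l']-f_l\nabla[f_l']-f_l'\nabla[f_l].
$$

Apply the linear map $\varphi\otimes e\mapsto\varphi\nabla[e]$, defined on $\mathcal B\otimes E'$, to (3.4). This gives

$$
\sum_\nu\varphi_\nu\nabla[e_\nu]-\nabla[\widetilde W]=\sum_l\lambda_l\nabla Y_l(U). \tag{3.5}
$$

Now set

$$
P=[\widetilde W]+\sum_\nu[\varphi_\nu]\big(Q_\nu-[e_\nu]\big)+\sum_l[\lambda_l]\,Y_l.
$$

The factors $Q_\nu-[e_\nu]$ and $Y_l$ vanish along $U$. Lemma 3.3 and (3.5) therefore yield $P(U)=\widetilde W$ and $\nabla P(U)=\Gamma$.

The polynomial $P$ has degree at most two in $u$ and at most two in $\bar u$. Since $(p+1)/2$ is an integer that is at least two,

$$
F_0(u)=|\ell_1(u)|^{p+1}\,P\big(u/\ell_1(u)\big)
$$

is a polynomial with the required homogeneity. Here $\ell_1$ corresponds to the constant function $1$, so $\ell_1(U)=1$ and $F_0(U)=\widetilde W$. For $v\in\mathbb C^m$,

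$$
\langle\nabla F_0(U),v\rangle=(p+1)\widetilde W\operatorname{Re}\ell_1(v)+\langle\Gamma,v-\ell_1(v)U\rangle=\langle\Gamma,v\rangle,
$$

by the first two identities in (3.2). ∎

Let $H_1,\dots,H_L$ be a basis of the real space of Hermitian forms on $\mathbb C^m$ that vanish on $U(X)$. These are the constraints to be penalized. Their common zero set can be larger than the cone over $U(X)$, so we must check the sign of $F_0$ on all of it.

**Lemma 3.5.** *For all large $n$, we have $F_0(u)>0$ at every nonzero common zero $u$ of $H_1,\dots,H_L$.*

*Proof.* Choose $N\ge1$, independent of $n$, such that every $V_i$ is a polynomial in $c$ of degree at most $N$ and the ideal of relations among $c_1,\dots,c_r$ is generated in degrees at most $N$. By (3.3), for large $n$ the space $\mathcal E_n$ contains all $c^I$ with $|I|\le N$.

Let $u\ne0$ be a common zero. If a complex-linear functional $\ell$ vanishes on $U(X)$, then so does $|\ell|^2$, and hence $\ell(u)=0$. The rule $\pi(\ell(U))=\ell(u)$ thus defines a linear functional $\pi$ on $\mathcal E_n$. The real and imaginary parts of a sesquilinear form, evaluated on the diagonal, are Hermitian forms. Therefore, for $e_i,e_i'\in\mathcal E_n$,

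$$
\sum_ie_i\overline{e_i'}=0\quad\Longrightarrow\quad\sum_i\pi(e_i)\overline{\pi(e_i')}=0. \tag{3.6}
$$

Since $|c|=1$, it follows that $\sum_j|\pi(c_je)|^2=|\pi(e)|^2$ whenever $e$ and all $c_je$ lie in $\mathcal E_n$.

Suppose that $\pi(1)=0$. By induction, $\pi(c^I)=0$ for $|I|\le N$, so $\pi(V_i)=0$. A second induction gives $\pi(V_ic^I)=0$ for $|I|\le n$. Then $u=0$, a contradiction. By homogeneity, we may therefore assume $\pi(1)=1$.

Put $\xi_j=\pi(c_j)$. Applying (3.6) to $c_j\cdot\bar1=1\cdot\overline{c_j}$ shows that $\xi_j$ is real. Applying it to $(c_je)\cdot\bar1=e\cdot\overline{c_j}$ shows that

$$
\pi(c_je)=\xi_j\pi(e)\qquad\text{whenever } e,\,c_je\in\mathcal E_n.
$$

On polynomials in $c$ of degree at most $N$, the functional $\pi$ is thus evaluation at $\xi$. In particular, $\xi$ satisfies all relations among the $c_j$, and defines a character $\sigma$. Extend $\sigma$ complex-linearly. Then

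$$
\pi(V_ic^I)=\xi^I\pi(V_i)=\sigma(V_ic^I)\qquad(|I|\le n),
$$

so $u=\sigma(U)$ entry by entry. Hence $F_0(u)=\sigma(F_0(U))=\sigma(\widetilde W)$, which is positive by Lemma 2.4(1). ∎

Combining these lemmas gives the main result of this section.

**Theorem 3.6.** *There are a defocusing form $F$ of degree $p+1$ and a smooth, nowhere vanishing solution $u_*$ of (NLS) on $Z$ such that*

$$
u_*(\lambda^2t,\lambda x)=\lambda^{-a}u_*(t,x),\qquad \lambda=e^{2\pi}.
$$

*Proof.* Fix a large $n$, and consider

$$
F_\beta(u)=F_0(u)+\beta\,|u|^{p-3}\sum_{l=1}^LH_l(u)^2.
$$

Since $p-3$ is even and nonnegative, this is a phase-invariant form of degree $p+1$. By Lemma 3.5, $\sum H_l^2$ is bounded below by a positive constant on the compact set $\{|u|=1,\ F_0\le0\}$. Hence $F_\beta$ is positive definite for large $\beta$.

The penalty vanishes to second order along $U$, so $\nabla F_\beta(U)=\Gamma$. For $v=\rho^{-a}U$, homogeneity gives

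$$
\nabla F_\beta(v)=\rho^{-ap}\Gamma=\rho^{-a-2}\Gamma=L_hv.
$$

It remains to take $u_*(t,x)=v(t/h,x)$ and $F=h^{-2}F_\beta$. ∎

## 4 Application to the Cauchy problem

The solution $u_*$ decays like $|x|^{-a}$ and has infinite energy. In this section we remove its tail without introducing a force. Self-similarity and compactness of $X$ give

$$
|\partial_t^k\partial_x^Iu_*|\le C_{k,I}\,\rho^{-a-2k-|I|},\qquad |u_*|\ge C^{-1}\rho^{-a}. \tag{4.1}
$$

### 4.1 An approximate solution

**Lemma 4.1.** *There is a smooth map $\tilde u$ on $Z$, equal to $u_*$ for $|x|\le1$ and to zero for $|x|\ge2$, whose residual*

$$
G=i\partial_t\tilde u+\Delta\tilde u-\nabla F(\tilde u)
$$

*is supported in $\{1\le|x|\le2\}$ and vanishes to infinite order at $t=0$.*

*Proof.* Take $\chi\in C_c^\infty(\{|x|<2\})$ with $\chi=1$ near $\{|x|\le1\}$. On $x\ne0$, (NLS) has a unique formal solution $\sum_k\phi_k(x)t^k/k!$ with $\phi_0=\chi u_*(0,\cdot)$. Each $\phi_k$ is a polynomial, without constant term, in the derivatives of $\phi_0$ and $\overline{\phi_0}$.

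Thus $\phi_k=\partial_t^ku_*(0,\cdot)$ for $0<|x|<1$, and $\phi_k=0$ for $|x|>2$. The differences $\phi_k-\chi\,\partial_t^ku_*(0,\cdot)$ are smooth and supported in $\{1\le|x|\le2\}$. By Borel's lemma, they are the time derivatives at $t=0$ of a smooth function $u_1$ with spatial support in the same annulus. Take $\tilde u=\chi u_*+u_1$. ∎

### 4.2 Proof of the main theorem

We correct $\tilde u$ by solving away from the singular time and passing to a limit, following the compactness method of Merle [8].

*Proof of Theorem 1.2.* We work on $0<t\le1$. The argument for negative times is the same, with time running backward and $|t|$ in place of $t$.

For $t_0>0$, let $\tilde u+w$ be the Schwartz solution of (NLS) on $t\ge t_0$ with $w(t_0)=0$. Then

$$
i\partial_tw+\Delta w=\mathcal N(w)-G,\qquad \mathcal N(w)=\nabla F(\tilde u+w)-\nabla F(\tilde u).
$$

For an integer $k\ge0$, we use the norm

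$$
\|w\|_k^2=\sum_{|I|\le k}t^{|I|}\|\partial_x^Iw\|_{L^2}^2.
$$

All constants below are independent of $t_0$.

Consider an interval starting at $t_0$ on which $\|w\|_{L^\infty}\le1$. Each term of $\mathcal N(w)$ is a monomial of degree $j\ge1$ in $(w,\bar w)$ times a monomial of degree $p-j$ in $\tilde u$ and its conjugate. The Moser product inequality [14, Appendix A] states that

$$
\|f_1f_2\|_{H^k}\le C_k\big(\|f_1\|_{L^\infty}\|f_2\|_{H^k}+\|f_2\|_{L^\infty}\|f_1\|_{H^k}\big).
$$

By rescaling $x$, it also holds for $\|\cdot\|_k$, uniformly in $t$. Hence the first monomial has norm at most $C_k\|w\|_k$. By (4.1) and $\rho\ge t^{1/2}$, applying $t^{|I|/2}\partial_x^I$ to the second monomial gives a function bounded by $C_It^{-a(p-j)/2}\le C_It^{-1}$. Therefore $\|\mathcal N(w)\|_k\le C_kt^{-1}\|w\|_k$.

Differentiating the weights $t^{|I|}$ contributes a term of the same size. The energy estimate thus reads

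$$
\frac{\mathrm d}{\mathrm dt}\|w\|_k\le\frac{C_k}t\|w\|_k+\|G\|_k.
$$

Since $G$ vanishes to infinite order at $t=0$, Gronwall's inequality yields

$$
\|w(t)\|_k\le\int_{t_0}^t\Big(\frac t{t'}\Big)^{C_k}\|G(t')\|_{H^k}\,\mathrm dt'\le C_{k,N}\,t^N\qquad\text{for all }k,N. \tag{4.2}
$$

We have $\|w\|_{H^k}\le t^{-k/2}\|w\|_k$, so Sobolev embedding gives $\|w(t)\|_{L^\infty}\le C't$. Choose $T\le1$ with $C'T\le\frac12$. By continuity and the continuation criterion, for every $t_0<T$ the solution exists on $[t_0,T]$ and satisfies (4.2) there.

For spatial decay, put $\langle x\rangle=(1+|x|^2)^{1/2}$. For $k\ge1$, the weighted energy estimate is

$$
\frac{\mathrm d}{\mathrm dt}\|\langle x\rangle^kw\|_{L^2}\le C_k\|\langle x\rangle^{k-1}\nabla w\|_{L^2}+\frac Ct\|\langle x\rangle^kw\|_{L^2}+\|\langle x\rangle^kG\|_{L^2}.
$$

By interpolation, the first term on the right is at most $C_k(\|\langle x\rangle^kw\|_{L^2}+\|w\|_{H^k})$. Gronwall's inequality and (4.2) give $\|\langle x\rangle^kw\|_{L^2}\le C_{k,N}t^N$. Thus every Schwartz seminorm of $w(t)$ is $O(t^N)$ for every $N$. The equation and (4.1) give the same bounds for all time derivatives of $w$.

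By the Arzelà–Ascoli theorem, we can pass to a limit along a sequence $t_0\downarrow0$. We obtain a correction $w$ on $(0,T]$ with the same bounds. Construct $w$ on $[-T,0)$ in the same way, decreasing $T$ if needed, and set $w(0)=0$. Then $w$ is smooth on $[-T,T]\times\mathbb R^d$.

The map $u=\tilde u+w$ is smooth away from $(0,0)$ and is a Schwartz solution for $t\ne0$. By continuity, it also solves (NLS) at $t=0$, $x\ne0$. Finally, (4.1) and $\rho(t,0)=|t|^{1/2}$ show that $\|u(t)\|_{L^\infty}$ is comparable to $|t|^{-a/2}=|t|^{-1/(p-1)}$, after decreasing $T$ once more. ∎

**Remark 4.2.** The rescaled solution $\lambda^au(\lambda^2t,\lambda x)$ has mass proportional to $\lambda^{2a-d}$ and energy proportional to $\lambda^{b-d}$. The same system therefore has blow-up solutions whose mass and energy are both arbitrarily small.

## 5 Conclusion

For every energy-supercritical pair $(d,p)$ with $p$ odd, we have constructed an unforced Schrödinger system with a positive definite potential of degree $p+1$ that blows up from Schwartz data. Hence positivity of the energy, the conservation laws, exact scaling and a polynomial nonlinearity do not together imply global regularity at any supercritical pair. Among odd powers $p\ge3$, the theorem omits only the subcritical pairs, where blow-up is impossible, and the two critical pairs.

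The construction gives no explicit bound on the number of components, and it does not make $F$ convex or unitarily invariant. It would be interesting to determine the least $m$ for a given pair. It would also be interesting to decide whether the cubic system in dimension five can blow up with the particular potential $F(u)=|u|^4/4$.
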